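\documentclass[11pt]{article}
\usepackage{latexsym,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sem}{\setminus}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Left}{Left}
\DeclareMathOperator{\Right}{Right}
\DeclareMathOperator{\diam}{diam}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}
\title{\bf Uniqueness of the Loop-Erasure of Plane Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that almost surely every initial segment of a plane Brownian path has exactly one loop-erasure. Outside a countable set of terminal times, it is the limit of the loop-erasures of arbitrary approximating curves. In particular, SLE$_2$ is a deterministic function of the Brownian motion. This proves a conjecture of Zhan and answers a question of Lawler, Schramm, and Werner.
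\end{abstract}

\section{Introduction}

Lawler \cite{Law80} erases the loops of a finite path on a graph in the order in which they are closed. What remains is a simple path whose vertices are arranged in the order of their last visits. This property also makes sense for a curve $X:[a,b]\to\C$. Let
$$L_X(z)=\sup\{t:X(t)=z\},$$
with $L_X(z)=-\infty$ if $X$ does not visit $z$. We call a simple arc $\gamma$, possibly a single point, an \emph{erasing arc} of $X$ if it starts from $X(a)$ and $L_X$ is nondecreasing along it. If it also ends at $X(b)$, it is a \emph{loop-erasure} of $X$. Arcs that differ by an increasing change of parameter are identified.

This is equivalent to the definition of Zhan \cite{Zhan}, who asks for an increasing function $w$ such that $\gamma[0,u]$ meets $X[w(u),b]$ only at $\gamma(u)=X(w(u))$. Indeed, such a function satisfies $L_X(\gamma(u'))<w(u)\le L_X(\gamma(u))$ for $u'<u$, and conversely one may take $w(u)=L_X(\gamma(u))$ for $u>0$. So $\gamma$ determines $w$ except at its jumps, where $w$ may be put at either end of the erased loop. Uniqueness always refers to $\gamma$.

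Lawler, Schramm, and Werner \cite{LSW04} proved that loop-erased random walk converges to SLE$_2$, and asked whether in the limit the SLE$_2$ curve is a deterministic function of the Brownian motion. Zhan \cite{Zhan} obtained the first existence theorem. He coupled a Brownian motion in a simply connected domain with a radial SLE$_2$ curve so that the motion first hits each initial arc of the curve at its tip. (Read literally, this makes the curve a loop-erasure of the time-reversed path. We will treat both directions of time.) He conjectured that the loop-erasure is almost surely unique and is given by a deterministic algorithm.

Later work concerns distributions. Sapozhnikov and Shiraishi \cite{SS} recovered the Brownian trace by adding an independent loop soup to SLE$_2$. Berestycki and Sauzedde \cite{BS} recovered the parametrized path, and proved that the random walk and its loop-erasure converge jointly. Cai \cite{Cai} showed that the recovery property characterizes the law of SLE$_2$, and Cai, Li, and Shiraishi \cite{CLS} proved the analogue in dimension three. Whether the Brownian path determines its loop-erasure is listed as open in both \cite{BS} and \cite{CLS}.

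In this paper we prove both parts of Zhan's conjecture. Uniqueness holds among all loop-erasures, with no assumption on how they are chosen, and for all terminal times at once. We also show that loop-erasure is a continuous operation at almost every Brownian path.

The proof squeezes all loop-erasures between two barriers. Take a Brownian excursion in the half plane and a small semicircle around its starting point. Cut the half plane along the semicircle, from the left end up to the first point that belongs to the excursion. Remove the cut by a conformal map, and repeat. No loop-erasure can pass to the left of these cuts. On the other hand, the maps are independent and explicit, and their composition converges to SLE$_2$ as the radius tends to $0$. The same holds from the right, so there is room for only one curve in between.

Several ingredients have precedents. The renewal at last exit times is close to Vir\'ag's decomposition into beads \cite{Vir}. Bauer \cite{Bau} approximated SLE by compositions of independent slit maps. The moment identities (\ref{moments}) reflect the Poisson kernel martingale of \cite{LSW04}. The principle that ordered solutions with the same law coincide is familiar from one-dimensional stochastic differential equations.

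\section{Plane Brownian Motion and Brownian Excursion}

Let $B$ be a standard complex Brownian motion started from $0$. Let $Z$ be the Brownian excursion from $0$ to $\infty$ in $\HH=\{\Imm z>0\}$: its real part is a Brownian motion and its imaginary part is an independent Bessel process of dimension $3$. We write $X[s,t]$ both for the restriction of a curve and for its range, and call $L_X(z)$ the \emph{label} of $z$. Distinct points of $X$ have distinct labels, so labels increase strictly along an erasing arc.

The \emph{timed version} of an erasing arc $\gamma$ of $X:[a,b]\to\C$ is the function $Y$ on $[a,b]$ such that $Y(t)$ is the first point of $\gamma$ on $X[t,b]$, or the last point of $\gamma$ if there is no such point. Our main result is the following.

\begin{Theorem}\label{main}
Almost surely (i) and (ii) hold.
\begin{itemize}
\item[(i)] For every $t\ge0$, $B[0,t]$ has exactly one loop-erasure $\gamma_t$.
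\item[(ii)] The map $t\mapsto\gamma_t$ is continuous in the Hausdorff metric at all but countably many $t$, including every $t$ with $B(t)\notin B[0,t)$. Let $t$ be a point of continuity, let $X_n$ be any curves that converge uniformly to $B[0,t]$, and let $\beta_n$ be any loop-erasure of $X_n$. Then the timed versions of $\beta_n$ converge uniformly to that of $\gamma_t$.
\end{itemize}
Moreover, let $\tau$ be the exit time of a simply connected domain $D\subsetneq\C$ containing $0$.
\begin{itemize}
\item[(iii)] The arc $\gamma_\tau$ is the reversal of a radial SLE$_2$ curve in $D$, aimed at $0$ and started according to harmonic measure. Almost surely the time-reversal of $B[0,\tau]$ also has exactly one loop-erasure, and this is such a radial SLE$_2$ curve.
\end{itemize}
\end{Theorem}

A piecewise linear curve is a walk on a finite plane graph, and its chronological erasure is a loop-erasure in our sense. So (ii) contains a deterministic algorithm: interpolate $B$ linearly, erase the loops, and let the mesh tend to $0$. It applies almost surely at each fixed time and at every exit time of a domain. The condition on $t$ is necessary, because $t\mapsto\gamma_t$ turns out to be right-continuous and the stopped paths $B(\cdot\wedge r)$, $r\uparrow t$, converge to $B[0,t]$.

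In this section we reduce Theorem \ref{main} to a statement about $Z$.

\begin{Lemma}\label{basic}
Let $Y$ be the timed version of an erasing arc $\gamma$ of $X:[a,b]\to\C$, and let $a<r<b$.
\begin{itemize}
\item[(a)] $Y$ is continuous and traces $\gamma$ monotonically. If $s<t$ and $Y(s)\ne Y(t)$, then $Y[s,t]\subset X[s,t]$. So the modulus of continuity of $Y$ is at most that of $X$.
\item[(b)] $Y[a,r]$ is an erasing arc of $X[a,r]$, and the rest of $\gamma$ lies in $X[r,b]$.
\item[(c)] An erasing arc of $X[a,r]$ that meets $X[r,b]$ at most in its last point is an erasing arc of $X$.
\end{itemize}
\end{Lemma}
{\bf Proof.} We have $Y=\gamma\circ u$, where $u$ is the generalized inverse of the strictly increasing function $L_X\circ\gamma$. So $u$ is continuous. The points of $\gamma$ from $Y(s)$ up to but excluding $Y(t)$ have labels in $[s,t)$, and taking the closure gives (a). In (b), the points before $Y(r)$ have labels less than $r$, which do not change when $X$ is restricted to $[a,r]$. By the continuity of $X$, the new label of $Y(r)$ is at least their supremum. In (c), only the label of the last point can change, and it can only increase. $\Box$

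\vskip 3mm

Let $\K(X)$ be the set of all limits $\lim z_n$, where $z_n$ lies on an erasing arc of a curve $X_n$ and $X_n\to X$ uniformly. We call $X$ \emph{stable} if it has a loop-erasure $\gamma$ with $\K(X)=\gamma$. A \emph{half-plane curve} is one that starts on $\R$ and lies in $\HH$ afterwards. For such $X$ we define $\K^+(X)$ and \emph{$\HH$-stability} in the same way, using only half-plane curves $X_n$ with the same starting point. These notions are invariant under time-change, and $\K$ commutes with M\"obius maps whose pole is off the curve.

If $X$ is stable in either sense, every erasing arc of $X$ is contained in $\gamma$, and so is an initial arc of $\gamma$. The loop-erasures of the approximating curves converge to $\gamma$ in the Hausdorff metric, since each subsequential limit is a connected subset of $\gamma$ containing both ends.

\begin{Lemma}\label{extend}
Let $X:[a,b]\to\C$. Suppose that $X[a,r]$ is stable, with loop-erasure $\gamma_r$, for a sequence of times $r\uparrow b$. Then $X$ has a loop-erasure $\gamma$, and every erasing arc of $X$ is an initial arc of $\gamma$. If $\gamma_r\to\gamma$ in the Hausdorff metric, then $X$ is stable. This convergence holds whenever $X(b)\notin X[a,b)$. The same is true for $\HH$-stability.
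\end{Lemma}
{\bf Proof.} Let $\alpha_r$ be $\gamma_r$ stopped at its first point $p_r$ on $X[r,b]$. By Lemma \ref{basic}(c), it is an erasing arc of $X$. By Lemma \ref{basic}(b), an erasing arc of $X$ is either an initial arc of $\alpha_r$, or consists of $\alpha_r$ followed by an arc in $X[r,b]$. So the arcs $\alpha_r$ increase, and their union together with $X(b)$ is a simple arc $\gamma$ along which the labels increase. The same alternative shows that every erasing arc is an initial arc of $\gamma$.

Applying Lemma \ref{basic}(b) to the approximating curves gives $\K(X)\subset\gamma_r\cup X[r,b]$. So $X$ is stable if $\gamma_r\to\gamma$. Finally, let $s_r$ be the label of $p_r$ for $X[a,r]$. Then $\gamma_r\subset\alpha_r\cup X[s_r,r]$ and $X(s_r)=p_r\to X(b)$. If $X(b)\notin X[a,b)$, this forces $s_r\to b$, and hence $\gamma_r\to\gamma$. The proof for $\K^+$ is identical. $\Box$

\vskip 3mm

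The next lemma lets us forget the beginning of a curve at a cut time.

\begin{Lemma}\label{cut}
Let $X:[0,b]\to\C$ and $0<a<s<b$. Suppose that $X[a,b]$ is a half-plane curve and $X[0,s]\cap X(s,b]=\emptyset$. Then $\K(X)\subset X[0,s]\cup\K^+(X[a,b])$.
\end{Lemma}
{\bf Proof.} Let $z\in\K(X)\sem X[0,s]$. Take $X_n\to X$, erasing arcs $\beta_n$ of $X_n$ with timed versions $Y_n$, and points $z_n\in\beta_n$ with $z_n\to z$. Fix $\delta>0$ so small that $z\notin X[0,s+\delta]$, and let $n$ be large. Then $z_n$ has label greater than $s+\delta$, so it does not come before $p_n:=Y_n(s+\delta)\in X_n[s+\delta,b]$.

Let $s_n\le s+\delta$ be the first time at which $Y_n=p_n$. The points $p_n$ stay a positive distance away from $X[0,s]$. By Lemma \ref{basic}(a), $X_n(s_n)=p_n$, so $\liminf s_n>s$. Thus the sets $X_n[s_n,b]$ also stay a positive distance away from $X[0,s]$. Moreover, $Y_n(s)\in X_n[0,s]\cap X_n[s,b]$, so $Y_n(s)\to X(s)$.

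Choose piecewise linear half-plane curves $P_n$ on $[a,s]$, from $X(a)$ to $Y_n(s)$, that converge to $X[a,s]$. Let $X_n'$ equal $P_n$ on $[a,s]$, $Y_n$ on $[s,s_n]$, and $X_n$ on $[s_n,b]$. For large $n$ this is a half-plane curve, and
$$\limsup_n\sup_{[a,b]}|X_n'-X|\le\diam X[s,s+\delta].$$
Follow a loop-erasure of $P_n$ until it first meets $Y_n[s,s_n]$, and from there follow $\beta_n$. Both $P_n$ and $Y_n[s,s_n)$ are disjoint from $X_n[s_n,b]$. So the labels for $X_n'$ increase along this arc, which is therefore an erasing arc of $X_n'$ containing $z_n$. Letting $\delta\to0$ along a diagonal sequence gives $z\in\K^+(X[a,b])$. $\Box$

\vskip 3mm

We include a direct proof of existence, since we need it at a fixed time.

\begin{Lemma}\label{exist}
Let $X$ be $B$ or $Z$, and let $T>0$. Almost surely $X[0,T]$ has a loop-erasure.
\end{Lemma}
{\bf Proof.} By scaling, let $T=1$. Let $X_n$ be the linear interpolation of $X$ with mesh $2^{-n}$. For dyadic $r\in(0,1]$ and large $n$, let $Y_{n,r}$ be the timed version of the chronological erasure of $X_n[0,r]$. If $q_{n,r}$ is the first time that $Y_{n,r}$ is on $X_n[r,1]$, then
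\begin{equation}\label{consistent}
Y_{n,1}(t)=Y_{n,r}(t\wedge q_{n,r}),\qquad t\le r.
\end{equation}
These curves are tight by Lemma \ref{basic}(a). Passing to a subsequence and using Skorokhod's representation, we may assume that $(X_n,(Y_{n,r})_r)$ converges almost surely to some $(X,(Y_r)_r)$. Originally $Y_{n,r}$ was a function of $X[0,r]$, and $X$ is a Feller process. So, given $X[0,r]$ and $Y_r$, the limit process after time $r$ is still a copy of $X$ started from $X(r)$.

For $r<1$, let $q_r$ be the first time that $Y_r$ is on $X[r,1]$. Clearly $\liminf q_{n,r}\ge q_r$. Fix a rational $q<r$, and suppose that $X[r,1]$ hits the continuum $Y_r[0,q]\subset X[0,q]$. Since points are polar, almost surely this continuum is not a point, and it is first hit before time $1$. We now use the strong Markov property, scaling, and Blumenthal's law. Immediately after this hit, in arbitrarily small annuli, $X$ goes around the hitting point and crosses itself in a way that persists under small uniform perturbations. Hence $X_n[r,1]$ hits $Y_{n,r}[0,q]$ for large $n$, that is, $q_{n,r}\le q$. This proves $q_{n,r}\to q_r$.

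Let $Y=Y_1$. By (\ref{consistent}), $Y(t)=Y_r(t\wedge q_r)$ for $t\le r$. So if $s<r$ and $Y(s)\in X[r,1]$, then $Y$ is constant on $[s,r]$. Also $Y(t)\in X[t,1]$ for every $t$. If $Y$ is not constant on $[s,t]$, choose a dyadic $r\in(s,t)$ such that it is not constant on $[s,r]$. Then $L_X(Y(s))<r<t\le L_X(Y(t))$. Thus $Y$ traces a loop-erasure of $X[0,1]$. $\Box$

\vskip 3mm

The following theorem will be proved in Sections 3 to 5.

\begin{Theorem}\label{excursion}
For each $T>0$, almost surely $Z[0,T]$ is $\HH$-stable.
\end{Theorem}

\noindent{\bf Proof of Theorem \ref{main} from Theorem \ref{excursion}.} We first fix $r>0$ and show that almost surely $B[0,r]$ is stable.

For each rational $\rho>0$, fix a M\"obius map $\phi_\rho$ from $\{|z|>\rho\}\cup\{\infty\}$ onto $\HH$. Almost surely $B$ avoids its pole, and $\phi_\rho(B)$ is a time-change of a Brownian motion $W$ started below $\R$. Let $u$ be rational. On the event $W(u)\in\HH$, let $g$ be the last time before $u$ at which $W$ is real. Given $g$, the imaginary part of $W[g,u]$ is a Brownian meander. Its law is absolutely continuous with respect to that of the Bessel process of dimension $3$ \cite[Chapter XII]{RY}, and the real part is an independent Brownian motion. By Theorem \ref{excursion}, almost surely all these curves $W[g,u]$ are $\HH$-stable. Since almost surely $B(r)\notin B[0,r)$, Lemma \ref{extend} gives the following. If $|B(r)|>\rho$ and $a$ is the last time before $r$ with $|B(a)|=\rho$, then $\phi_\rho(B[a,r])$ is $\HH$-stable.

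Burdzy \cite[Theorem 2.2]{Bur} proved that almost surely there are arbitrarily small $s>0$ with $B[0,s]\cap B(s,r]=\emptyset$. Given such an $s$, take a rational $\rho<\min_{[s,r]}|B|$, so that $a<s$. Let $\gamma'$ be the loop-erasure of $B[a,r]$, and let $\gamma$ be a loop-erasure of $B[0,r]$, which exists by Lemma \ref{exist}. By Lemma \ref{cut},
$$\gamma\subset\K(B[0,r])\subset B[0,s]\cup\gamma'.$$
Each of $\gamma$ and $\gamma'$ runs in $B[0,s]$ up to the point $B(s)$, and in $B(s,r]$ afterwards. The second part of $\gamma$ is contained in that of $\gamma'$ and has the same ends, so the two are equal. Hence $\K(B[0,r])\subset B[0,s]\cup\gamma$. Letting $s\to0$ shows that $B[0,r]$ is stable.

We now work on the event that $B[0,r]$ is stable for all rational $r$. Then (i) follows from Lemma \ref{extend}.

For $t<t'$, Lemmas \ref{basic}(b) and \ref{extend} show that $\gamma_{t'}$ consists of an initial arc of $\gamma_t$ ending on $B[t,t']$, followed by an arc in $B[t,t']$. So $t\mapsto\gamma_t$ is right-continuous, and therefore has only countably many discontinuities. By Lemma \ref{extend}, $B[0,t]$ is stable if $t$ is a point of continuity or if $B(t)\notin B[0,t)$. Conversely, stability applied to the stopped paths shows that $t$ is a point of continuity.

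To finish (ii), let $Y$ be the timed version of $\gamma_t$. The timed versions of $\beta_n$ are equicontinuous; let $Y'$ be a subsequential limit. Then $Y'[0,t]\subset\gamma_t$ and $Y'(r)\in B[r,t]$, so $Y'(r)$ never comes before $Y(r)$ on $\gamma_t$. If $Y'\ne Y$, then for some rational $r<t$ the subarc from $Y(r)$ to $Y'(r)$ is nondegenerate. This subarc lies in $B[r,t]$. By Lemma \ref{basic}(b), it also lies in $Y'[0,r]\subset\K(B[0,r])=\gamma_r$. But $\gamma_r$ is a measurable function of $B[0,r]$, being the Hausdorff limit of the erasures of linear interpolations. As points are polar, almost surely $B(r,\infty)$ misses a dense subset of $\gamma_r$ for every rational $r$. So $Y'=Y$.

For (iii), a conformal map of $D$ onto a disc or a half plane induces a homeomorphism between the ranges of the stopped paths, and so preserves loop-erasures. In the disc, couple stopped simple random walks with $B[0,\tau]$ so that they converge uniformly after a time-change. By (ii), their loop-erasures converge to $\gamma_\tau$. By \cite[Theorem 1.1]{LSW04}, the limit in law of these loop-erasures is the reversed radial SLE$_2$ curve.

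In the half plane, start the Brownian motion from $i$. By Williams' theorem \cite[Chapter VII]{RY}, its time-reversal is a translate of $Z$ run up to the last time at which $\Imm Z=1$. By Theorem \ref{excursion} and Lemma \ref{extend}, almost surely $Z[0,t]$ has exactly one loop-erasure for every $t$. So the time-reversal has exactly one. It must be the radial SLE$_2$ curve in Zhan's coupling described in Section 1. $\Box$

\section{Schramm-Loewner Evolution}

Let $\X$ be the space of half-plane curves $X:[0,\infty)\to\C$ with $X(0)=0$ and $X(t)\to\infty$, with the topology of uniform convergence in the spherical metric. For $X\in\X$, let $\Left(X)$ and $\Right(X)$ be the components of $\HH\sem X$ that adjoin the negative and the positive real axis. They are disjoint.

We recall what we need about chordal SLE; see \cite{Law05,RS}. The Loewner equation driven by a piecewise continuous real function $\xi$ is
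$$\partial_tg_t(z)=\frac{2}{g_t(z)-\xi(t)},\qquad g_0(z)=z.$$
We write $f_t=g_t-\xi(t)$. If $\xi$ is $\sqrt2$ times a standard real Brownian motion, then almost surely there is a simple curve $\eta\in\X$ such that $f_t$ maps $\HH\sem\eta[0,t]$ conformally onto $\HH$. This is the chordal SLE$_2$ curve. Its law is symmetric about the imaginary axis. Suppose that driving functions $\xi_k$ converge locally uniformly to $\xi$ and that $t_k\to t$. By Gronwall's inequality, their maps at the times $t_k$ converge to $f_t$, uniformly on compact subsets of $\HH\sem\eta[0,t]$.

Say that a compact set $C\subset\HH$ is \emph{$\delta$-flat} under a map $f$ if $f$ is defined on $C$ and $f(C)\subset\{z\in\HH:|z+x|<\delta x\}$ for some $x>0$.

\begin{Proposition}\label{flat}
Almost surely, for every $\delta>0$, every compact $C\subset\Left(\eta)$ is $\delta$-flat under $f_t$ for all large $t$.
\end{Proposition}
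{\bf Proof.} Fix $z_0\in C$. The number $\pi^{-1}\arg f_t(z_0)$ is the harmonic measure from $z_0$ of the negative axis and the left side of $\eta[0,t]$. It is at least the probability that a Brownian motion from $z_0$ leaves $\Left(\eta)$ outside $\eta[t,\infty)$. So $\arg f_t(z_0)\to\pi$. By the Schwarz-Pick lemma, the hyperbolic diameter of $f_t(C)$ in $\HH$ is at most that of $C$ in $\Left(\eta)$. Hence $|f_t(z)-f_t(z_0)|=O(\Imm f_t(z_0))=o(|f_t(z_0)|)$, uniformly for $z\in C$. $\Box$

\section{Barriers}

This section is deterministic. For $0<\theta<\pi$, let $A_\theta=\{e^{i\varphi}:\theta\le\varphi\le\pi\}$ and $v=\sin^2(\theta/2)$. The map $m(z)=(1+z)/(1-z)$ preserves $\HH$ and takes $A_\theta$ to the segment $[0,i\cot(\theta/2)]$. Composing it with $m\mapsto w=\sqrt{m^2+\cot^2(\theta/2)}$ and $w\mapsto2vw/(w+v^{-1/2})$, we get a conformal map of $\HH\sem A_\theta$ onto $\HH$:
$$\Phi_\theta(z)=\frac{R\,(R+z-1)}{2z},\qquad R=\sqrt{z^2-2z\cos\theta+1},$$
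where $R\sim z$ at $\infty$. It sends the tip $e^{i\theta}$ to $0$ and the interval $(-1,\infty)$ into $(0,\infty)$. It is jointly continuous in $\theta$ and $z\in(\HH\sem A_\theta)\cup\{e^{i\theta},\infty\}$. Expanding at $0$, where $R=1$, and at $\infty$, we find
\begin{equation}\label{expansion}
\Phi_\theta'(0)=v^2,\qquad \Phi_\theta(z)=z-(2-3v)+\frac{1-v^2}{z}+O(z^{-2}).
\end{equation}

For $X\in\X$, let $\Theta=\Theta(X)\in(0,\pi)$ be the largest argument of a point of $X$ on the unit circle, and let $\sigma=L_X(e^{i\Theta})$. Define $SX\in\X$ by
$$SX(t)=\Phi_\Theta(X(\sigma+t)),\qquad t\ge0.$$
We iterate this step, and put
$$\Theta_j=\Theta(S^{j-1}X),\qquad G_n=\Phi_{\Theta_n}\circ\dots\circ\Phi_{\Theta_1},\qquad O_n(X)=G_n^{-1}(\Left(S^nX)).$$
The set $O_n(X)$ is open and connected, and does not change under a time-change of $X$.

\begin{Lemma}\label{barrier}
No erasing arc of $X\in\X$ meets $O_n(X)$. If $\gamma\in\X$ is a simple curve whose initial arcs are erasing arcs of $X$, then $O_n(X)\subset\Left(\gamma)$.
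\end{Lemma}
{\bf Proof.} Call a simple arc \emph{admissible} for $X$ if it starts on $[0,\infty)$, lies in $\HH$ afterwards, and $L_X$ is nondecreasing along it. The value $-\infty$ is allowed. Erasing arcs are admissible. Let $E(X)$ be the union of all admissible arcs.

Once an admissible arc touches $X$, it stays on $X$. Before that, it is joined to the positive axis in the complement of $X$. So
\begin{equation}\label{notleft}
E(X)\cap\Left(X)=\emptyset.
\end{equation}
By the maximality of $\Theta$, the arc $A_\Theta$ lies in $\Left(X)$ except for its two ends. Hence an admissible arc can meet $A_\Theta$ only at $e^{i\Theta}$.

Let $\beta$ be an admissible arc that ends at $z\in\HH\sem A_\Theta$. If it passes through $e^{i\Theta}$, discard the part before that point. Then $\Phi_\Theta(\beta)$ starts on $[0,\infty)$ and lies in $\HH$ afterwards. For $y\in\beta$, the label of $\Phi_\Theta(y)$ for $SX$ is $L_X(y)-\sigma$ if $L_X(y)\ge\sigma$, and is $-\infty$ otherwise. So $\Phi_\Theta(\beta)$ is admissible for $SX$, and $\Phi_\Theta(z)\in E(SX)$.

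By induction, $G_n(z)\in E(S^nX)$ for every $z\in E(X)$ in the domain of $G_n$. Applying (\ref{notleft}) to $S^nX$ proves the first statement. The second follows because $O_n(X)$ is connected and adjoins the negative axis near $-\infty$. $\Box$

\vskip 3mm

Call $X\in\X$ \emph{regular} if it visits $e^{i\Theta}$ only once and the function $\Theta$ is continuous at $X$.

\begin{Lemma}\label{robust}
Suppose that $X,SX,\dots,S^{n-1}X$ are regular, $X_j\to X$ in $\X$, and $z_j\to z\in O_n(X)$. Then $z_j\in O_n(X_j)$ for large $j$.
\end{Lemma}
{\bf Proof.} We have $\Theta(X_j)\to\Theta(X)$. Every limit point of $\sigma(X_j)$ is a time at which $X$ visits $e^{i\Theta}$, so $\sigma(X_j)\to\sigma(X)$. By the joint continuity of $\Phi$, $SX_j\to SX$. By induction, the first $n$ angles converge and $S^nX_j\to S^nX$. So the image of $z_j$ under the map $G_n$ of $X_j$ is eventually defined, and tends to $G_n(z)$. Join a small closed disc around $G_n(z)$ to the negative axis by a path, so that both avoid $S^nX$. For large $j$ they also avoid $S^nX_j$. $\Box$

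\section{Distribution of the Barriers}

We use the restriction property of the excursion \cite{Vir,LSW03}. First, $Z$ avoids $A_\theta$ with probability $\Phi_\theta'(0)$. Second, $\Phi_\theta$ maps an excursion started from $z\in\HH\sem A_\theta$ and conditioned to avoid $A_\theta$ to a time-changed excursion started from $\Phi_\theta(z)$.

\begin{Lemma}\label{renewal}
Almost surely $Z$ is regular. The variable $V=\sin^2(\Theta(Z)/2)$ has density $2v$ on $(0,1)$. Up to a time-change, $SZ$ is a copy of $Z$ independent of $\Theta(Z)$.
\end{Lemma}
{\bf Proof.} The function $\Theta$ is upper semicontinuous on $\X$. Almost surely, for every rational $\theta<\Theta(Z)$, the excursion visits both sides of the unit circle immediately after it first hits $A_\theta$. This gives lower semicontinuity at $Z$. If $e^{i\Theta}$ were visited both before and after a rational time $q$, then $Z(q,\infty)$ would hit the point of $Z[0,q]$ on the unit circle with the largest argument. This has probability $0$. So $Z$ is regular. The law of $V$ follows from (\ref{expansion}), since $\PP[\Theta<\theta]=\Phi_\theta'(0)=v^2$.

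Fix $\theta$. On the event $\Theta\ge\theta$, let $\sigma_\theta$ be the last time that $Z$ visits $A_\theta$. Given $Z[0,\sigma_\theta]$, the curve $\Phi_\theta(Z(\sigma_\theta+\cdot))$, translated to start from $0$, is a time-changed copy of $Z$. This is the last exit decomposition. To see it, fix $h>0$ and consider the successive stopping times at which $\Imm\Phi_\theta(Z)$ first reaches $h$ after a new visit to $A_\theta$. There are finitely many. By the strong Markov and restriction properties, after the last of them $\Phi_\theta(Z)$ is, given the past, a time-changed excursion started at height $h$. Now let $h\to0$.

Let $\theta_k=2^{-k}\lfloor2^k\Theta\rfloor$, which is positive for large $k$. For each $\theta$, the event $\theta_k=\theta$ is determined by $Z[0,\sigma_\theta]$. So, given $\theta_k>0$ and its value, the translated curve $\Phi_{\theta_k}(Z(\sigma_{\theta_k}+\cdot))$ is a time-changed copy of $Z$. As $k\to\infty$, we have $\theta_k\uparrow\Theta$ and $\sigma_{\theta_k}\downarrow\sigma$. By the joint continuity of $\Phi$, these curves converge to $SZ$. This proves the last statement. $\Box$

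\vskip 3mm

Thus the angles $\Theta_j$ of $Z$ are independent and identically distributed, all the curves $S^nZ$ are almost surely regular, and $S^nZ$ is a time-changed copy of $Z$ independent of $G_n$.

By (\ref{expansion}), growing the arc $A_\Theta$ from $-1$ takes Loewner time $\Delta=(1-V^2)/2$. During this time the driving function increases from $-1$ to $U=2-3V$. Since $\EE V=2/3$ and $\EE V^2=1/2$,
\begin{equation}\label{moments}
\EE U=0,\qquad\EE U^2=\tfrac12=2\,\EE\Delta.
\end{equation}
The absence of drift in (\ref{moments}) is what makes the left and right barriers meet.

For $X\in\X$, let
$$\OO^-(X)=\bigcup_{k,n\ge1}k^{-1}O_n(kX).$$
Define $\OO^+(X)$ by reflecting $X$ in the imaginary axis, forming $\OO^-$, and reflecting back. We write $\OO^\pm$ for $\OO^\pm(Z)$.

\begin{Lemma}\label{compare}
For any compact sets $C_1,\dots,C_l\subset\HH$,
$$\PP[C_i\subset\OO^-\text{ for some }i]\ge\PP[C_i\subset\Left(\eta)\text{ for some }i].$$
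The same holds for $\OO^+$ and $\Right(\eta)$.
\end{Lemma}
{\bf Proof.} Let $F_{k,n}(z)=k^{-1}G_n(kz)$, where $G_n$ is constructed from $kZ$. Note that $kZ$ is a time-changed copy of $Z$. The map $F_{k,n}$ is the centered Loewner map at time $k^{-2}\sum_{j\le n}\Delta_j$ for a piecewise continuous driving function $\xi_k$, where $(U_j,\Delta_j)$ are independent copies of $(U,\Delta)$. At that time $\xi_k$ equals $k^{-1}\sum_{j\le n}U_j$, and during the next step it stays within $2/k$ of this value.

By (\ref{moments}), Donsker's theorem, and the law of large numbers, $\xi_k$ converges in law, locally uniformly, to $\sqrt2$ times a Brownian motion. Fix $t>0$ and take $n=\lfloor4tk^2\rfloor$. Then the Loewner time of $F_{k,n}$ tends to $t$ in probability. Flatness is an open condition, so
$$\liminf_{k\to\infty}\PP[\text{some }C_i\text{ is $\delta$-flat under }F_{k,n}]\ge\PP[\text{some }C_i\text{ is $\delta$-flat under }f_t].$$

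Let $\psi(\delta)$ be the probability that $\{z\in\HH:|z+1|<\delta\}\subset\Left(Z)$. Then $\psi(\delta)\to1$ as $\delta\to0$. The set $\Left(S^n(kZ))$ is independent of $F_{k,n}$, and its law is scale invariant. So, given $F_{k,n}$, a set that is $\delta$-flat under $F_{k,n}$ lies in $k^{-1}O_n(kZ)$ with probability at least $\psi(\delta)$. Hence
$$\PP[C_i\subset\OO^-\text{ for some }i]\ge\psi(\delta)\,\PP[\text{some }C_i\text{ is $\delta$-flat under }f_t].$$
Let $t\to\infty$, using Proposition \ref{flat}, and then let $\delta\to0$. The statement for $\OO^+$ follows by symmetry. $\Box$

\vskip 3mm

For $X\in\X$, we define $\K^+(X)\subset\C$ as before, using convergence in $\X$.

\begin{Proposition}\label{squeeze}
There is a random simple curve $\Gamma\in\X$, with the law of chordal SLE$_2$, such that almost surely $\K^+(Z)\subset\Gamma$.
\end{Proposition}
{\bf Proof.} By Lemmas \ref{barrier} and \ref{robust}, almost surely $\K^+(Z)$ is disjoint from $\OO^-\cup\OO^+$.

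The sets $\OO^-$ and $\OO^+$ are also disjoint from each other. To see this, approximate $Z$ in $\X$ by piecewise linear curves $X_j$ with finitely many pieces, the last being a ray. By Lemma \ref{robust}, a common point would lie in $\OO^-(X_j)\cap\OO^+(X_j)$ for large $j$. By Lemma \ref{barrier}, it would be both to the left and to the right of the chronological erasure of $X_j$.

Let $Q$ be a finite union of open discs in $\HH$ with rational centers and radii. We claim that
\begin{align*}
\PP[Q\subset\OO^-]&\ge\PP[Q\subset\Left(\eta)]=\PP[Q\cap\Right(\eta)=\emptyset]\\
&\ge\PP[Q\cap\OO^+=\emptyset]\ge\PP[Q\subset\OO^-].
\end{align*}
The first inequality is Lemma \ref{compare} applied to compact sets exhausting $Q$. The equality holds because every point of $\eta$ is on the boundary of $\Right(\eta)$. The second inequality is Lemma \ref{compare} applied to the points of a countable dense subset of $Q$. The last holds because $\OO^-\cap\OO^+=\emptyset$. So all these probabilities are equal.

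The probabilities $\PP[Q\subset\OO^-]$ determine the law of the random open set $\OO^-$. Hence $\OO^-=\Left(\Gamma)$ for a curve $\Gamma$ with the law of $\eta$. Equality in the last step, together with symmetry, shows that almost surely every rational disc in $\HH$ that misses $\OO^-$ is contained in $\OO^+$. Thus $\Right(\Gamma)\subset\OO^+$. Since $\K^+(Z)\subset\HH\cup\{0\}$ avoids both sides of $\Gamma$, it lies in $\Gamma$. $\Box$

\vskip 3mm

\noindent{\bf Proof of Theorem \ref{excursion}.} By Lemma \ref{exist}, Proposition \ref{squeeze}, and the Markov property, almost every path $Z[0,T]$ has the following three properties. It has a loop-erasure $\gamma$. It satisfies $Z(T)\notin Z[0,T)$. For almost every continuation $Z'\in\X$ of it, $\K^+(Z')$ lies in a simple curve $\Gamma'\in\X$. Fix such a path.

Let $X_n\to Z[0,T]$ be half-plane curves started from $0$, and let $Y_n$ be timed versions of erasing arcs of $X_n$. By Lemma \ref{basic}(a), it suffices to show that every subsequential uniform limit $Y$ of $(Y_n)$ lies in $\gamma$. Suppose not, and let
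$$t_0=\inf\{t:Y(t)\notin\gamma\}<T.$$
The set $Y[0,t_0]$ is contained in both $\gamma$ and $Z[0,t_0]$, so it misses $Z(T)$. Choose an initial arc $J$ of $\gamma$ that contains $Y[0,t_0]$, extends strictly beyond it, and misses $Z(T)$. As $J$ is a simple arc, there is a path from $Z(T)$ to $\infty$ in $\HH\sem J$. This path also avoids $Y[0,t_1]$ for some $t_1>t_0$. So the continuation avoids the compact set $J\cup Y[0,t_1]$ after time $T$ with positive probability. Pick such a continuation $Z'$ for which $\Gamma'$ exists.

By Lemma \ref{basic}(c), $J$ is an erasing arc of $Z'$, so it is an initial arc of $\Gamma'$. Extend $X_n$ by
$$X_n(t)=Z'(t)+(X_n(T)-Z(T))\max\{T+1-t,0\},\qquad t\ge T.$$
For large $n$ the extended curves belong to $\X$, and they converge to $Z'$. They avoid $Y_n[0,t_1]$ after time $T$, so $Y_n[0,t_1]$ is still an erasing arc. Hence $Y[0,t_1]\subset\Gamma'$. Now $Y(t_0)$ lies on the initial arc $J$ of $\Gamma'$ and is not its last point. By continuity, $Y(t)\in J\subset\gamma$ for all $t$ slightly larger than $t_0$. This contradicts the definition of $t_0$. $\Box$

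\section{Some Remarks}
\begin{itemize}
\item Let $\tau$ be the exit time of a domain, and suppose that random curves $X_n$ converge in law to $B[0,\tau]$ up to time-change. If $\beta_n$ is a loop-erasure of $X_n$, then Theorem \ref{main}(ii) and Skorokhod's representation show that $(X_n,\beta_n)$ converges in law to $(B[0,\tau],\gamma_\tau)$. In particular, the SLE$_2$ curve in the coupling of \cite{BS} is a function of the Brownian motion. For random walks on plane graphs, convergence of the erasure alone is due to Yadin and Yehudayoff \cite{YY}. Here neither a graph nor a Markov property is needed.

\item The first part of the proof of Lemma \ref{extend} also works for $b=\infty$. So the whole excursion $Z$ almost surely has exactly one loop-erasure. By Proposition \ref{squeeze}, it is the chordal SLE$_2$ curve $\Gamma$. This identification uses no lattice model.

\item Uniqueness for the time-reversal extends to every domain with $\tau<\infty$ whose complement in the sphere has countably many components. Almost surely the motion leaves through a component that is not a point. Then $\tau$ is also the exit time of the simply connected complement of that component.

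\item Our argument depends on the distinction between left and right. It does not treat walks on graphs with crossing edges, whose discrete erasure need not be a loop-erasure of the interpolated curve. Nor does it settle the problem in dimension three, which is also raised in \cite{CLS}.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{Bau} R. O. Bauer. Discrete L\"owner evolution. {\it Ann. Fac. Sci. Toulouse Math.} 12, 2003.
\bibitem{BS} N. Berestycki and I. Sauzedde. Brownian paths as loop-decorated SLEs. arXiv:2602.04673, 2026.
\bibitem{Bur} K. Burdzy. Cut points on Brownian paths. {\it Ann. Probab.} 17:1012--1036, 1989.
\bibitem{Cai} G. Cai. The Brownian loop-catcher. arXiv:2607.18070, 2026.
\bibitem{CLS} G. Cai, X. Li, and D. Shiraishi. Characterization and scaling limit of three-dimensional loop-erased random walk and random-walk loop-catchers. arXiv:2610.12047, 2026.
\bibitem{Law80} G. F. Lawler. A self-avoiding random walk. {\it Duke Math. J.} 47:655--693, 1980.
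\bibitem{Law05} G. F. Lawler. {\it Conformally Invariant Processes in the Plane}. Amer. Math. Soc., 2005.
\bibitem{LSW03} G. F. Lawler, O. Schramm, and W. Werner. Conformal restriction: the chordal case. {\it J. Amer. Math. Soc.} 16:917--955, 2003.
\bibitem{LSW04} G. F. Lawler, O. Schramm, and W. Werner. Conformal invariance of planar loop-erased random walks and uniform spanning trees. {\it Ann. Probab.} 32:939--995, 2004.
\bibitem{RY} D. Revuz and M. Yor. {\it Continuous Martingales and Brownian Motion}, third edition. Springer, 1999.
\bibitem{RS} S. Rohde and O. Schramm. Basic properties of SLE. {\it Ann. of Math.} 161:883--924, 2005.
\bibitem{SS} A. Sapozhnikov and D. Shiraishi. On Brownian motion, simple paths, and loops. {\it Probab. Theory Related Fields} 172:615--662, 2018.
\bibitem{Vir} B. Vir\'ag. Brownian beads. {\it Probab. Theory Related Fields} 127:367--387, 2003.
\bibitem{YY} A. Yadin and A. Yehudayoff. Loop-erased random walk and Poisson kernel on planar graphs. {\it Ann. Probab.} 39:1243--1285, 2011.
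\bibitem{Zhan} D. Zhan. Loop-erasure of plane Brownian motion. arXiv:1001.3189, 2010.
\end{thebibliography}

\end{document}
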